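# The inverse Galois problem for symplectic groups over prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Sp}_{2n}(p)$ is the Galois group of a regular extension of $\mathbb Q(t)$ for every $n\ge3$ and every odd prime $p$. The same holds for $\mathrm{Sp}_{2n}(\mathbb Z_p)$. With known results for $n\le2$ and for $p=2$, this settles the inverse Galois problem for the simple groups $\mathrm{PSp}_{2n}(p)$. We also obtain explicit realizations over non-prime fields.

## 1. Introduction

Call a finite or profinite group *regular over* $\mathbb Q$ if it is the Galois group of an extension of $\mathbb Q(t)$ in which $\mathbb Q$ is algebraically closed. By Hilbert's irreducibility theorem, a finite group with this property is a Galois group over every number field.

Torsion points of abelian varieties realize $\mathrm{GSp}_{2n}(p)$ over $\mathbb Q$. The Weil pairing makes the multiplier cyclotomic, so for odd $p$ this gives neither $\mathrm{Sp}_{2n}(p)$ nor the simple group $\mathrm{PSp}_{2n}(p)$.

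### Previous results

* Zywina realized $\mathrm{PSL}_2(p)$ [Z1] and $\mathrm{PSp}_4(p)\cong\Omega_5(p)$ [Z2] over $\mathbb Q$ for all $p\ge5$. The group $\mathrm{PSp}_4(3)$ is covered by [R].
* For general $n$, rigidity gives $\mathrm{PSp}_{2n}(p)$ for odd $p\not\equiv\pm1\pmod{24}$ with $p\nmid n$ (Reiter [R]), and $\mathrm{Sp}_{2n}(2)$ (Häfner [Hä]). See [MM, Ch. II].
* Thompson–Völklein [TV] and Dettweiler–Reiter [DR1] realize symplectic groups over $\mathbb F_q$ when the rank is large compared with $q$.
* Automorphic methods realize *one of* $\mathrm{PSp}_{2n}(p^f)$ and $\mathrm{PGSp}_{2n}(p^f)$. They do so for infinitely many $f$ when $p$ is fixed [KLS], and for a positive density of $p$ when $f$ is fixed [ADSW].

The recent papers [DR2], [N] and [CG] treat linear and unitary groups. To my knowledge, there was no $n\ge3$ for which $\mathrm{PSp}_{2n}(p)$ was known to be a Galois group over $\mathbb Q$ for all large $p$.

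### New results

**Theorem A.** *For every $n\ge3$ and every odd prime $p$, the groups $\mathrm{Sp}_{2n}(p)$ and $\mathrm{Sp}_{2n}(\mathbb Z_p)$ are regular over $\mathbb Q$.*

Passing to the quotient by the centre and adding the known cases gives the following.

**Corollary.** *Every simple group $\mathrm{PSp}_{2n}(p)$ with $p$ prime is a Galois group over $\mathbb Q$.*

**Theorem B.** *Let $m\ge8$ be a multiple of $4$ and let $p\nmid m$ be prime. Let $\zeta\in\overline{\mathbb F}_p$ have order $m$, and put $\mathbb F_q=\mathbb F_p(\zeta+\zeta^{-1})$. Then $\mathrm{Sp}_{2n}(q)$ is regular over $\mathbb Q$ for all $n\ge2\varphi(m)+3$. In particular:*

1. *$\mathrm{Sp}_{2n}(q)$ is regular over $\mathbb Q$ for every odd $q$ and every $n\ge q+4$.*
2. *Given $f\ge1$ and $\epsilon>0$, there are an integer $n_1$ and a set of primes $p$ of density $>1-\epsilon$ for which $\mathrm{Sp}_{2n}(p^f)$ is regular over $\mathbb Q$ for all $n\ge n_1$.*

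The double covers $\mathrm{SL}_2(p)$ and $\mathrm{Sp}_4(p)$ are not treated here.

### Method

Our construction resembles the mechanism used by Chidambaram and Goodman [CG] to realize $\Gamma\mathrm U_3(\ell)$. Imaginary multiplication on an abelian variety gives representations $\rho_\lambda$ and $\rho_{\bar\lambda}$. An involution of the base exchanges them, and the Weil pairing puts them in duality.

In [CG] the involution generates the Galois group of the imaginary quadratic field. We use a *geometric* involution instead, for a family of abelian surfaces with multiplication by $\mathbb Q(i)$. We arrange that $\rho_\lambda\oplus\rho_{\bar\lambda}$ descends with a *symmetric* pairing into $\mathbb F_p(1)$. Its first cohomology is then symplectic, and Poincaré duality cancels the cyclotomic multiplier.

We vary this cohomology by quadratic twists, which is Katz's middle convolution [K, DR1]. As in [Ha] and [CG], a transvection then forces the image to be maximal. Here no local monodromy supplies a transvection directly, so we produce one by a group-theoretic argument (§4). Weight-two cohomology was used for other groups in [Z1], [Z2] and [DR2].

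Besides standard étale cohomology, we use the following results, with $p$ and $q$ odd.

* **Dickson** [G, Thm. 2.8.4]. If $c\neq0$ and $\mathbb F_q=\mathbb F_p(c)$, then $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ generate $\mathrm{SL}_2(q)$, unless $q=9$ and the projective image is $A_5$.
* **Zalesskii–Serezhkin** [ZS]. For $N>2$, an irreducible subgroup of $\mathrm{GL}_N(q)$ generated by transvections is conjugate to a group $\mathrm{SL}_N$, $\mathrm{SU}_N$ or $\mathrm{Sp}_N$ over a subfield.
* **Carayol** [C, Thm. 2]. A residually absolutely irreducible representation over the integers of a $p$-adic field, with traces in $\mathbb Z_p$, is defined over $\mathbb Z_p$.
* **Lifting** [LSTX]. For $n\ge2$, no proper closed subgroup of $\mathrm{Sp}_{2n}(\mathbb Z_p)$ surjects onto $\mathrm{Sp}_{2n}(p)$.

## 2. An orthogonal sheaf of rank four

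Fix an odd prime $p$ and an integer $n_0\ge3$. We treat two cases together.

* **Case I:** $m=4$, $k=\mathbb F_p$ and $n=n_0$.
* **Case II:** $m$ and $k=\mathbb F_q$ are as in Theorem B, and $n=n_0+2\varphi(m)$.

We write $i$ for a square root of $-1$ in $\mathbb C$ or in $\bar k$. A *standard system* of loops for a finite subset of $\mathbb C$ is the usual free basis of simple loops about its points, whose ordered product encircles them all.

**Proposition 1.** *There are a dense open set $U=\mathbb A^1_{\mathbb Q}\setminus S$, a lisse $k$-sheaf $F$ of rank $4$ on $U$, and a standard system $\gamma_1,\dots,\gamma_r$ for $S(\mathbb C)$, with monodromies $A_1,\dots,A_r\in\mathrm{GL}(V)$, such that the following hold.*

(a) *There is a perfect symmetric pairing $F\times F\to k(1)$ on $U$.*

(b) *The $A_j$ act absolutely irreducibly on $V$.*

(c) *Each $A_j$ has one of three types:*

1. *an involution, possibly $-1$;*
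2. *unipotent with two Jordan blocks of size $2$, which occurs for at most one $j$;*
3. *semisimple with eigenvalues $\xi,\xi,\xi^{-1},\xi^{-1}$, where $\xi$ has order $m$. This occurs only in Case II, and there for exactly the last $\varphi(m)$ indices.*

(d) *$\sum_j\operatorname{rank}(A_j-1)=2n+2$ and $\operatorname{rank}(A_1\cdots A_r+1)=2$.*

(e) *$A_1$ and $A_2$ are involutions with two-dimensional $(-1)$-eigenspaces. With $Q=A_1A_2$, the operator $Q+Q^{-1}$ acts on the $(-1)$-eigenspace of $A_1$ with eigenvalues $2i$ and $-2i$.*

(f) *In Case II, deleting the last $\varphi(m)$ matrices gives the tuple of Case I for $n_0$, up to extension of scalars and conjugation.*

### Construction

Write $n_0=2d+e+4h$ with $d,e\in\{1,2\}$ and $h\ge0$. Let
$$L=\mathbb Q(w),\qquad \sigma(w)=-2/w,\qquad x=w-2/w,\qquad K=L^\sigma=\mathbb Q(x).$$
The double cover $\pi:\mathbb P^1_w\to\mathbb P^1_x$ is ramified at $w=\pm\sqrt{-2}$. Both preimages of a real $x$ are real. Put
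$$u_1=\frac{w^2}{2},\qquad u_2=\frac{w(w-1)}{w+2},\qquad u=u_e^{\,d}.$$
Then $\sigma(u)=1/u$ and $\deg u=2d$.

The zeros and poles of $u$ are $w=0,\infty$, lying over $x=\infty$, and, if $e=2$, also $w=1,-2$, lying over $x=-1$. Their multiplicities are powers of $2$. The critical values of $u_1$ are $0,\infty$, and those of $u_2$ are $-5\pm2\sqrt6$. So $u$ has no critical value on the unit circle.

**A quartic character.** Let $T$ be the circle group $X^2+Y^2=1$ over $\mathbb Q$. The fourth power map on $T$ is a Galois étale cover with constant cyclic group $\{(\pm1,0),(0,\pm1)\}$. Pull it back along
$$(X,Y)=\Big(\frac{2u}{u^2+1},\ \frac{u^2-1}{u^2+1}\Big).$$
This gives a character $\psi:G_L\to\mu_4(\bar k)$. Since $\sigma$ sends $(X,Y)$ to its inverse $(X,-Y)$, we have $\psi^\sigma=\psi^{-1}$. Geometrically, $\psi$ is a quartic Kummer character of $X+iY=i(u-i)/(u+i)$.

**An elliptic curve.** Consider the classical family of $\mathbb Q$-curves
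$$E_s:\quad y^2=z^3+4z^2+2(1+s)z .$$
It has discriminant $2^9(1+s)^2(1-s)$ and $c_4=32(5-3s)$. Its singular fibres are $\mathrm I_2,\mathrm I_1,\mathrm{III}^*$ at $s=-1,1,\infty$. Its quotient by $(0,0)$ is $y^2=z^3-8z^2+8(1-s)z$, which is the twist of $E_{-s}$ by $-2$.

Take $s=Y\in L$ and $g(x)=\prod_{a=1}^{2h}(x-a)$. Let $\mathcal E/L$ be the quadratic twist of $E_s$ by $wg(x)$. We have $\sigma(s)=-s$, and $\sigma(wg)\equiv-2wg$ modulo squares. Hence $\mathcal E^\sigma$ is $2$-isogenous to $\mathcal E$ over $L$. Thus $W=\mathcal E[p]\otimes\bar k$ satisfies
$$W^\sigma\cong W,\qquad W^\vee(1)\cong W.\tag{1}$$

**An arc.** Let $w_0=\sqrt{-2}$. Since $\sigma$ fixes $w_0$, we have $\varepsilon:=u(w_0)=\pm1$. Let $C$ be the half of the unit circle that joins $i$ to $-i$ through $\varepsilon$. Let $\tilde C$ be its lift under $u$ through $w_0$.

The involution $\sigma$ preserves and reverses $\tilde C$. So $\pi(\tilde C)$ is an embedded arc from $x_1=\pi(w_0)$ to a point $x_2$ above which $u=\pm i$. This arc contains no real point, because $w_0$ is the only point of $\tilde C$ at which $u$ is real. Let $\Delta$ be a thin closed disc around the arc.

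**An auxiliary character.** In Case I put $\eta=1$.

In Case II let $Z$ be the set of primitive $m$-th roots of unity in $\overline{\mathbb Q}$. Residues identify $H^1(\mathbb P^1_{\overline{\mathbb Q}}\setminus Z,\mathbb Z/m)$ with the families $(a_z)_{z\in Z}$ in $\operatorname{Hom}(\mu_m,\mathbb Z/m)$ having sum zero. The family defined by $a_z(z)=1$ is Galois invariant. It has sum zero because $a_{1/z}=-a_z$. Since the curve has a rational point, this class descends to $\mathbb Q$.

After an affine substitution over $\mathbb Q$, we get a character $\eta_0:G_L\to\mu_m(\bar k)$ with $\varphi(m)$ branch points, each of index $m$, all arbitrarily close to any chosen rational point. We place them in one component of $\pi^{-1}(D)$. Here $D$ is a small disc that avoids $\Delta$, the branch points of $\pi$, and the images of the singularities of $\psi$ and $\mathcal E$. Put $\eta=\eta_0/\eta_0^\sigma$. As a topological local system, $\eta$ is trivial outside $\pi^{-1}(D)$.

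**The sheaf.** In both cases $\theta=\psi\eta$ takes values in $\mu_m$ and satisfies $\theta^\sigma=\theta^{-1}$. Define
$$\bar F=\operatorname{Ind}_{G_L}^{G_K}(\theta\otimes W),$$
and let $S$ be its set of finite singularities. In Case I, $\theta\otimes W$ is the $\lambda$-torsion representation of an abelian surface with multiplication by $\mathbb Z[i]$, namely the twist of $\mathcal E\otimes\mathbb Z[i]$ by $\psi$.

### Proof of Proposition 1

*Local monodromy.* At the ramification points of $\pi$, the representation $\theta\otimes W$ is unramified. Where $u=\pm i$, the monodromy of $W$ has eigenvalues $i,-i$, and that of $\theta$ is $\pm i$. At the zeros and poles of $u$, the curve $E_s$ has a fibre $\mathrm I_b$ with $b$ a power of $2$, so its monodromy mod $p$ is a nontrivial unipotent. Finally, $wg$ has odd order at $w=0$ and $w=\infty$.

The singularities of $\bar F$ are therefore as follows, where $J$ is a unipotent Jordan block of size $2$.

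| Points of the $x$-line | Number | Monodromy |
|---|---|---|
| $\pm2\sqrt{-2}$ | $2$ | $\operatorname{diag}(1,1,-1,-1)$ |
| images of $u=\pm i$ (all non-real) | $2d$ | $\operatorname{diag}(1,1,-1,-1)$ |
| zeros of $g$ | $2h$ | $-1$ |
| $-1$, if $e=2$ | $e-1$ | $J\oplus J$ |
| points in $D$ (Case II) | $\varphi(m)$ | $\operatorname{diag}(\xi,\xi,\xi^{-1},\xi^{-1})$ |
| $\infty$ | $1$ | $-(J\oplus J)$ |

Choose the standard system so that $\gamma_1,\gamma_2$ go around $x_1,x_2$, with product freely homotopic to $\partial\Delta$. In Case II, take the loops about the points of $D$ last and keep the other loops outside $D$. This gives (c), (d) and (f) over $\bar k$.

*The product $Q$.* The boundary $\ell$ of the disc $\pi^{-1}(\Delta)$ covers $\partial\Delta$ twice. So $Q$ exchanges the two summands of the induced representation, and $Q^2$ acts on each as the monodromy of $\theta\otimes W$ along $\ell$.

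The loop $u(\ell)$ encircles $C$ once, and so encircles both $i$ and $-i$. Hence $\psi$ is trivial on $\ell$. So are $\eta$ and the quadratic character of $wg$, which are unramified on $\pi^{-1}(\Delta)$. It remains to compute the monodromy of $E_s$.

On the $u$-sphere minus $\{0,\infty,\pm i\}$, the loop $u(\ell)$ is homotopic, up to orientation, to a loop around the real half-line from $0$ to $\infty$ through $-\varepsilon$. The function $s$ maps this half-line homeomorphically onto $[-1,1]$, with ramification index $2$ at both ends.

Let $T_\pm=1+N_\pm$ be the monodromies of $E_s$ at $s=\pm1$, taken along this segment. Their product is inverse to the monodromy at $s=\infty$, so it has trace $0$. Hence $\operatorname{tr}(N_-N_+)=-2$, and
$$\operatorname{tr}(T_-^2T_+^2)=2+4\operatorname{tr}(N_-N_+)=-6.$$
Thus $Q$ has characteristic polynomial $X^4+6X^2+1$.

Since $p$ is odd, this polynomial has four distinct roots $\pm\lambda^{\pm1}$, and $(\lambda+\lambda^{-1})^2=-4$. The involution $A_1$ inverts $Q$, so it exchanges the eigenlines for $\lambda$ and $\lambda^{-1}$, and those for $-\lambda$ and $-\lambda^{-1}$. Its $(-1)$-eigenspace therefore has one line in each of these two planes. This proves (e).

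*Irreducibility.* By (f) we may assume $\eta=1$. In this paragraph we restrict to geometric monodromy.

The two local monodromies of $W$ in $\pi^{-1}(\Delta)$ have eigenvalues $\pm i$. Their product has trace $-6\ne\pm2$, so they have no common eigenvector. Hence $W$ is irreducible.

Suppose that $\theta\otimes W\cong\theta^{-1}\otimes W$. Then $W\cong W\otimes\psi^2$, so $W$ is a sum of two characters on the kernel of the nontrivial quadratic character $\psi^2$. That kernel contains the inertia group at $w=0$, which does not act semisimply. This is a contradiction. Mackey's criterion now gives (b).

*Descent.* The trace of $\bar F$ is $(\theta+\theta^{-1})\operatorname{tr}W$ on $G_L$ and is zero elsewhere. So it takes values in $k$. An absolutely irreducible representation of a finite group in characteristic $p$ is defined over its trace field. Hence $\bar F=F\otimes_k\bar k$ for a $k$-sheaf $F$.

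*The pairing.* By (1),
$$(\theta\otimes W)^\vee(1)\cong\theta^{-1}\otimes W\cong(\theta\otimes W)^\sigma.$$
Inducing gives $\bar F^\vee(1)\cong\bar F$, and hence $F^\vee(1)\cong F$. By Schur's lemma, the resulting perfect pairing is symmetric or alternating.

The $A_j$ are isometries of this pairing. So the $(-1)$-eigenspace of $A_1$ is a nondegenerate plane, and $Q+Q^{-1}$ is self-adjoint on it. A self-adjoint operator on a symplectic plane is scalar, but $Q+Q^{-1}$ is not scalar there, by (e). The pairing is therefore symmetric, which proves (a). ∎

## 3. The symplectic representation

Let $\mathcal Z=\{(x,t)\in U\times U:x\ne t\}$, and let $f:\mathcal Z\to U$ be the projection to $t$. Let $\mathcal K$ be the pullback of $F$ by $x$, twisted by the quadratic character of $\sqrt{x-t}$. Define
$$\mathcal H=\operatorname{im}\big(R^1f_!\mathcal K\to R^1f_*\mathcal K\big).$$
The complement of $\mathcal Z$ in $\mathbb P^1\times U$ is finite étale over $U$, and we are in characteristic zero. Hence these sheaves are lisse, commute with base change, and agree over $\mathbb C$ with their topological versions (see [DW]). Let $H$ be a geometric fibre of $\mathcal H$.

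**Lemma 2.** *The arithmetic fundamental group $\pi_1(U)$ preserves a nondegenerate alternating form $\omega:H\times H\to k$.*

*Proof.* By Proposition 1(a) and Poincaré duality, the pairing
$$R^1f_!\mathcal K\times R^1f_*\mathcal K\longrightarrow R^2f_!\,k(1)=k$$
is perfect, and its target is the constant sheaf on $U$. It induces a perfect pairing on $\mathcal H$. This is alternating, because the pairing on $\mathcal K$ is symmetric and the cup product in degree one is anticommutative. ∎

Let $G\subseteq\mathrm{Sp}(H)$ be the geometric monodromy group. By Lemma 2, **if $G=\mathrm{Sp}(H)$, then $\mathrm{Sp}(H)$ is regular over $\mathbb Q$.**

### Generators of $G$

The following formulas are a form of those in [DR1] and [DW]. We derive them for completeness.

Let $t$ move in a large open disc containing $S$, and take the base point of the $x$-line on its boundary. The fundamental group of a fibre of $f$ is free on a standard system $\delta,\gamma_1,\dots,\gamma_r$, where $\delta$ goes around $t$. It acts on $V$ by $\delta\mapsto-1$ and $\gamma_j\mapsto A_j$.

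Every class in $H^1$ contains a unique cocycle $z$ with $z(\delta)=0$. We record it by the vectors $v_j=z(\gamma_j)$. The class lies in $H$ exactly when it is trivial at every puncture. Put
$$M_j=(A_j-1)V,\qquad M=\bigoplus_jM_j.$$
Then
$$H=\Big\{(v_j)\in M:\ \sum_jA_1\cdots A_{j-1}v_j\in(A_1\cdots A_r+1)V\Big\}.$$
The map $(v_j)\mapsto\sum A_1\cdots A_{j-1}v_j$ has image $\sum M_j$, which is $V$ by irreducibility. So Proposition 1(d) gives $\dim H=2n$.

Moving $t$ around the $j$-th point acts through Artin's pure braid automorphism
$$\delta\mapsto(\delta\gamma_j)\delta(\delta\gamma_j)^{-1},\qquad \gamma_j\mapsto\delta\gamma_j\delta^{-1},\qquad \gamma_l\mapsto\kappa\gamma_l\kappa^{-1}\quad(l<j).$$
Here $\kappa=\delta\gamma_j\delta^{-1}\gamma_j^{-1}$, and $\gamma_l$ is fixed for $l>j$. The composite of $z$ with this automorphism takes the following values:

* $-2v_j$ at $\delta$;
* $-v_j$ at $\gamma_j$;
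* $v_l+2(A_l-1)v_j$ at $\gamma_l$ for $l<j$;
* $v_l$ at $\gamma_l$ for $l>j$.

Subtract the coboundary of $v_j$ to restore the normalization. We find that $G$ is generated by the restrictions to $H$ of the operators
$$B_j=1+\iota_j\,\mathrm{pr}_j\tag{2}$$
on $M$. Here $\mathrm{pr}_j:M\to M_j$ is the projection, and $\iota_j:M_j\to M$ is given by
$$\mathrm{pr}_l\,\iota_j(v)=\begin{cases}(A_l-1)v&l<j,\\-(A_j+1)v&l=j,\\-(A_l-1)v&l>j.\end{cases}\tag{3}$$
Each $\iota_j$ is injective, since a nonzero vector in its kernel would be a common eigenvector of the $A_l$.

**Lemma 3.** *$G$ is absolutely irreducible on $H$. Moreover $(B_j-1)H=\iota_jM_j$, and the $B_j$ act trivially on $M/H$.*

*Proof.* Extend scalars to $\bar k$. Let $N\subseteq M$ be a nonzero subspace stable under the $B_j$, and put $N_j=\mathrm{pr}_jN$. Then $\iota_jN_j\subseteq N$, so (3) gives $(A_l-1)N_j\subseteq N_l$ for all $l,j$. Thus $\sum N_j$ is a nonzero invariant subspace of $V$, and so equals $V$. Applying $A_l-1$ gives $N_l=M_l$.

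Hence every such $N$ contains $H'=\sum\iota_jM_j$. In particular $H'$ is irreducible, $H'\subseteq H$, and $(B_j-1)H=\iota_jM_j$.

By (2), the action on $M/H'$ is trivial. Since the $\iota_j$ are injective, $H$ has no nonzero fixed vector. Being self-dual, it has no nonzero trivial quotient either. So $H=H'$. ∎

We have $B_j\iota_j=-\iota_jA_j$. On $H$, the three types of Proposition 1(c) therefore give:

1. $(B_j-1)^2=0$;
2. $\operatorname{rank}(B_j-1)=2$;
3. $B_j$ is semisimple, with eigenvalues $-\xi$ and $-\xi^{-1}$ twice each, and $1$ with multiplicity $2n-4$.

**Lemma 4.** *$G$ is primitive on $\bar H=H\otimes\bar k$.*

*Proof.* Suppose that $G$ permutes the summands of a nontrivial direct sum decomposition. It does so transitively, by Lemma 3. If an element $B$ has a cycle of length $l\ge2$ on the summands, then its minimal polynomial is divisible by some $X^l-\lambda$. To see this, take an eigenvector of $B^l$ in one summand of the cycle.

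This is impossible in type 1, since $p$ is odd. It is also impossible in type 3: there $l\le3$, while the ratios of distinct eigenvalues have order at least $m/2\ge4$.

So there is a generator of type 2, and it alone permutes the summands transitively. Its fixed space then has dimension at most $n$. But that dimension is $2n-2>n$, a contradiction. ∎

**Lemma 5.** *In Case I, there is a totally isotropic plane $P\subset H$ such that $G$ has at least $p^2$ elements $B$ with $(B-1)H\subseteq P$.*

*Proof.* For $j=1,2$ put $H_j=\iota_jM_j$. These are planes, and they are totally isotropic because $(B_j-1)^2=0$. On $M_1$, where $A_1=-1$, we have
$$c:=\mathrm{pr}_1\iota_2\,\mathrm{pr}_2\iota_1=-(A_1-1)(A_2-1)=-(2+Q+Q^{-1}).$$
By Proposition 1(e), $c$ has the distinct nonzero eigenvalues $-2\pm2i$. So $\mathrm{pr}_1\iota_2$ and $\mathrm{pr}_2\iota_1$ are isomorphisms, while $\mathrm{pr}_1\iota_1=\mathrm{pr}_2\iota_2=0$. It follows that $H$ is the direct sum of $H_1$, $H_2$ and the common fixed space of $B_1$ and $B_2$.

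Identify $M_1^2$ with $H_1\oplus H_2$ by $(v,v')\mapsto\iota_1v+\iota_2(\mathrm{pr}_1\iota_2)^{-1}v'$. Then
$$B_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B_2=\begin{pmatrix}1&0\\c&1\end{pmatrix}$$
in $\mathrm{SL}_2(R)$, where $R=\mathbb F_p[c]$ has $p^2$ elements. We claim that they generate $\mathrm{SL}_2(R)$.

If $p\equiv3\pmod4$, then $R=\mathbb F_{p^2}$ and Dickson's theorem applies. Its exception does not occur. Indeed, for $p=3$ the product $B_1B_2$ has trace $\pm2i$, so its square has trace $0$. It thus has projective order $4$, and $A_5$ has no element of that order.

If $p\equiv1\pmod4$, then $R=\mathbb F_p\times\mathbb F_p$ and $c=(c_1,c_2)$ with $c_1\ne c_2$. The group surjects onto both factors $\mathrm{SL}_2(p)$. If it were proper, Goursat's lemma would give an automorphism of $\mathrm{PSL}_2(p)$ matching the two pairs of generators. Such an automorphism is conjugation by an element of $\mathrm{GL}_2(p)$. The generators have trace $2$, so this conjugation matches them exactly, with no signs. The traces of their products then give $2+c_1=2+c_2$, a contradiction.

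The claim is proved. Now take $P=H_1$ and the upper unitriangular matrices in $\mathrm{SL}_2(R)$. ∎

## 4. Producing a transvection

**Proposition 6.** *Let $(H,\omega)$ be a symplectic space over $\mathbb F_p$, with $p$ odd. Let $G\subseteq\mathrm{Sp}(H)$ be irreducible and primitive on $\bar H=H\otimes\overline{\mathbb F}_p$. Suppose that, for some totally isotropic plane $P$, at least $p^2$ elements $B\in G$ satisfy $(B-1)H\subseteq P$. Then $G$ contains a transvection.*

*Proof.* Identify $\mathrm{Sym}^2H$ with $\mathfrak{sp}(H)$ by
$$(ab)(v)=\tfrac12\big(\omega(a,v)b+\omega(b,v)a\big).$$
For a totally isotropic subspace $I$, the map $\alpha\mapsto1+\alpha$ is an isomorphism from $\mathrm{Sym}^2I$ onto the group of $B\in\mathrm{Sp}(H)$ with $(B-1)H\subseteq I$. Thus
$$X_I=\{\alpha\in\mathrm{Sym}^2I:1+\alpha\in G\}$$
is an $\mathbb F_p$-subspace, and $B\cdot X_I=X_{BI}$ for $B\in G$.

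Suppose that $G$ contains no transvection. Then no $X_I$ has an element of rank one. For a totally isotropic plane $P$, the determinant is therefore an anisotropic quadratic form on $X_P$, and so $\dim X_P\le2$.

Call $P$ *good* if $\dim X_P=2$. Good planes exist by hypothesis. If $P$ is good, the determinant has exactly two isotropic lines on $X_P\otimes\overline{\mathbb F}_p$. So
$$X_P\otimes\overline{\mathbb F}_p=\langle a^2,a'^2\rangle$$
for a basis $a,a'$ of $P\otimes\overline{\mathbb F}_p$. Call the lines $\langle a\rangle$ and $\langle a'\rangle$ the *axes* of $P$. The group $G$ permutes the set of all axes.

**Step 1. The pairing between two good planes $P,P'$ does not have rank one.**

Suppose that it does, and let $b$ span $P'\cap P^\perp$. The planes $X_{P'}$ and $bP'$ lie in the three-dimensional space $\mathrm{Sym}^2P'$, so they share a nonzero element $\beta=bb'$. Since $\beta$ has rank two, $b'\notin\langle b\rangle$.

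The element $B=1+\beta\in G$ fixes $b$. It acts on $P$ by $v\mapsto v+\mu(v)b$, where $\mu$ is a nonzero linear form. So it preserves the totally isotropic space $I=P+\langle b\rangle$.

Extend $\mu$ to $\mathrm{Sym}^2P$ by $\mu(vv')=\mu(v)\mu(v')$. The kernel is a plane containing an element of rank one, so it differs from $X_P$. Choose $\alpha\in X_P$ with $\mu(\alpha)\ne0$. Then $X_I$ contains
$$B\cdot\alpha+B^{-1}\cdot\alpha-2\alpha=2\mu(\alpha)\,b^2,$$
which has rank one. This is a contradiction.

**Step 2. If two good planes $P,P'$ pair perfectly, then their axes are spanned by dual bases.**

Choose dual bases of $P$ and $P'$. The groups $1+X_P$ and $1+X_{P'}$ act trivially on $(P\oplus P')^\perp$. On $P\oplus P'$ they consist of the matrices $\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$ with $\alpha\in X$ and $\left(\begin{smallmatrix}1&0\\\beta&1\end{smallmatrix}\right)$ with $\beta\in X'$. Here $X$ and $X'$ are planes of symmetric $2\times2$ matrices whose nonzero elements are invertible.

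The adjugate is a linear involution of the three-dimensional space of symmetric matrices. So some nonzero $\alpha\in X$ has $\operatorname{adj}\alpha\in X'$, and hence $\alpha^{-1}\in X'$. Then $G$ contains
$$\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\alpha^{-1}&1\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}=\begin{pmatrix}0&\alpha\\-\alpha^{-1}&0\end{pmatrix}.$$
Conjugating by this element shows that $\alpha\beta\alpha\in X$ for all $\beta\in X'$. The identity
$$\alpha\beta\alpha=\operatorname{tr}(\alpha\beta)\,\alpha-\det(\alpha)\operatorname{adj}\beta$$
now gives $X=\operatorname{adj}X'$.

This relation persists under extension of scalars and change of dual bases. Take the basis of $P\otimes\overline{\mathbb F}_p$ along its axes. Then $X$ spans the diagonal matrices, and hence so does $X'$. This proves Step 2.

Steps 1 and 2 together show:

$(*)$ *Every axis is orthogonal to at least one of the two axes of each good plane.*

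**Step 3. A contradiction.**

Form the graph whose vertices are the axes, joining two axes when they are not orthogonal. The spans of its connected components are mutually orthogonal and are permuted by $G$. By irreducibility their sum is $\bar H$. The sum is direct, because $\omega$ is nondegenerate. By primitivity, the graph is connected.

We show that its diameter is at most $2$. Otherwise there is a shortest path $\langle a_0\rangle,\langle a_1\rangle,\langle a_2\rangle,\langle a_3\rangle$ of length $3$. Let $P$ be a good plane with axis $\langle a_2\rangle$, and let $0\ne\alpha\in X_P$. By $(*)$, the vector $a_1$ is orthogonal to the other axis of $P$. Hence
$$(1+\alpha)a_1=a_1+\nu a_2\quad\text{with }\nu\ne0.$$
This vector spans an axis joined to both $\langle a_0\rangle$ and $\langle a_3\rangle$, so the path was not shortest.

The two axes of a good plane are distinct and orthogonal. As the diameter is at most $2$, they have a common neighbour. This contradicts $(*)$. ∎

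## 5. Proofs of the theorems

**Lemma 7.** *In either case, if $G$ contains a transvection, then $G=\mathrm{Sp}(H)$.*

*Proof.* Let $N\trianglelefteq G$ be generated by the transvections in $G$. By Lemmas 3 and 4 and Clifford's theorem, $\bar H$ is a multiple of one irreducible $N$-module. The multiplicity is one, since a transvection $B$ has $\operatorname{rank}(B-1)=1$.

As $N$ preserves an alternating form, the Zalesskii–Serezhkin theorem gives a basis in which $N=\mathrm{Sp}_{2n}(q')$ for a subfield $\mathbb F_{q'}\subseteq k$. In Case I this finishes the proof.

In Case II, let $B$ be a generator of type 3, and let $B'$ be obtained by raising its entries to the power $q'$. Since $B$ normalizes $N$, the matrix $B^{-1}B'$ centralizes $N$, so it is scalar. For both $B$ and $B'$, the only eigenvalue of multiplicity greater than $2$ is $1$. Hence the scalar is $1$, and
$$\operatorname{tr}B=2n-4-2(\xi+\xi^{-1})\in\mathbb F_{q'}.$$
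So $\mathbb F_{q'}=k$ and $N=\mathrm{Sp}(H)$. ∎

### Proof of Theorem A

Work in Case I. By Lemmas 3–5 and Proposition 6, $G$ contains a transvection. By Lemma 7, $G=\mathrm{Sp}_{2n}(p)$. By Lemma 2, the arithmetic monodromy group is no larger. So $\mathrm{Sp}_{2n}(p)$ is regular over $\mathbb Q$.

For the $p$-adic statement, repeat the construction with the Tate module of $\mathcal E$, and with $\psi$ valued in $\mu_4(\overline{\mathbb Q}_p)$. The induced representation has traces in $\mathbb Z_p$. By Carayol's theorem it gives a lisse $\mathbb Z_p$-sheaf $\mathbf F$ lifting $F$, with fibre $\mathbf V$.

As before, $\mathbf F\otimes\mathbb Q_p$ has a symmetric or alternating perfect pairing into $\mathbb Q_p(1)$. Since $F$ is irreducible, a multiple of this pairing is perfect on $\mathbf F$. Its reduction is symmetric by Proposition 1 and Schur's lemma, so the pairing is symmetric. Applying §3 with $\mathbb Q_p$-coefficients gives
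$$\pi_1(U)\to\mathrm{Sp}(\mathbf H),\qquad\dim_{\mathbb Q_p}\mathbf H=2n.$$

The table of local monodromies is unchanged, so $A_j-1$ has the same rank over $\mathbb Q_p$ as over $\mathbb F_p$. Hence $\mathbf M=\bigoplus(A_j-1)\mathbf V$, with the action (2), reduces to $M$. Both $(\mathbf M\otimes\mathbb Q_p)/\mathbf H$ and $M/H$ are trivial modules of dimension $2$. By the Brauer–Nesbitt theorem, any $\pi_1(U)$-stable lattice in $\mathbf H$ therefore reduces, geometrically, to the irreducible module $H$.

Such a lattice is self-dual once the form is rescaled. So the arithmetic image lies in $\mathrm{Sp}_{2n}(\mathbb Z_p)$, and the geometric image surjects onto $\mathrm{Sp}_{2n}(p)$. By the lifting theorem, both images equal $\mathrm{Sp}_{2n}(\mathbb Z_p)$. ∎

For example, when $n=3$ the construction gives, for every odd $p$, an $\mathrm{Sp}_6(p)$-cover of $\mathbb P^1_{\mathbb Q}$ branched only at $\infty$ and the roots of $(t^2+4)(t^2+8)$.

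### Proof of Theorem B

Work in Case II, with $n_0=n-2\varphi(m)$. By Lemmas 2 and 7, it suffices to find a transvection in $G$.

Put $r_0=r-\varphi(m)$, and let $G_0\subseteq G$ be generated by $B_1,\dots,B_{r_0}$. By (2), the projection $M\to\bigoplus_{j\le r_0}M_j$ is equivariant for these operators, and they fix its kernel pointwise. By Proposition 1(f), its target is the module $M$ of Case I with scalars extended to $k$.

By Lemma 3 and Case I, the $G_0$-module $H$ therefore has exactly one nontrivial composition factor. On that factor $G_0$ acts as $\mathrm{Sp}_{2n_0}(p)$ in its natural representation. The kernel of $G_0\to\mathrm{Sp}_{2n_0}(p)$ is unipotent, so it is a $p$-group.

Lift $-1$ to an involution $\tau\in G_0$. By the Frattini argument, the centralizer $C_\tau$ of $\tau$ in $G_0$ surjects onto $\mathrm{Sp}_{2n_0}(p)$. It preserves the eigenspaces $H^\pm$ of $\tau$. It acts on $H^-$ by the natural representation, and on $H^+$ through a $p$-group.

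Since $\mathrm{Sp}_{2n_0}(p)$ is perfect, the kernel of $C_\tau\to\mathrm{GL}(H^+)$ still surjects onto it. This kernel therefore contains a transvection of $H$, which proves the main assertion.

*Proof of (1).* By Theorem A we may assume that $q$ is not prime. Let $m$ be whichever of $q\pm1$ is divisible by $4$. Then $m\ge8$, and no proper subfield of $\mathbb F_q$ has cardinality $\equiv\pm1\pmod m$. So $\mathbb F_p(\zeta+\zeta^{-1})=\mathbb F_q$. Finally, $2\varphi(m)+3\le m+3\le q+4$.

*Proof of (2).* Take $m=4\ell$, where $\ell\equiv1\pmod f$ is an odd prime. The degree of $\mathbb F_p(\zeta+\zeta^{-1})$ is the order of $p$ in
$$(\mathbb Z/4\ell)^\times/\{\pm1\}\cong(\mathbb Z/\ell)^\times.$$
This order equals $f$ for a set of primes $p$ of density $\varphi(f)/(\ell-1)$. By Dirichlet's theorem, these conditions are independent for distinct $\ell$, and the sum of their densities diverges. So finitely many $\ell$ cover a set of primes of density $>1-\epsilon$. Take $n_1$ to be the largest of the corresponding numbers $2\varphi(4\ell)+3$. ∎

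## References

[ADSW] S. Arias-de-Reyna, L. Dieulefait, S. W. Shin, G. Wiese, *Compatible systems of symplectic Galois representations and the inverse Galois problem III*, Math. Ann. 361 (2015).

[C] H. Carayol, *Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet*, Contemp. Math. 165 (1994).

[CG] S. Chidambaram, P. Goodman, *Computing residual representations of abelian threefolds with imaginary multiplication*, arXiv preprint, September 2026.

[DR1] M. Dettweiler, S. Reiter, *An algorithm of Katz and its application to the inverse Galois problem*, J. Symbolic Comput. 30 (2000).

[DR2] M. Dettweiler, S. Reiter, *On Galois realizations of special linear groups*, arXiv:2309.14115.

[DW] M. Dettweiler, S. Wewers, *Variation of local systems and parabolic cohomology*, Israel J. Math. 156 (2006).

[G] D. Gorenstein, *Finite Groups*, 2nd ed., Chelsea, 1980.

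[Hä] F. Häfner, *Einige orthogonale und symplektische Gruppen als Galoisgruppen über $\mathbb Q$*, Math. Ann. 292 (1992).

[Ha] C. Hall, *Big symplectic or orthogonal monodromy modulo $\ell$*, Duke Math. J. 141 (2008).

[K] N. Katz, *Rigid Local Systems*, Ann. of Math. Studies 139, Princeton, 1996.

[KLS] C. Khare, M. Larsen, G. Savin, *Functoriality and the inverse Galois problem*, Compos. Math. 144 (2008).

[LSTX] A. Landesman, A. Swaminathan, J. Tao, Y. Xu, *Lifting subgroups of symplectic groups over $\mathbb Z/\ell\mathbb Z$*, Res. Number Theory 3 (2017).

[MM] G. Malle, B. H. Matzat, *Inverse Galois Theory*, 2nd ed., Springer, 2018.

[N] S. Nesterov, *Simple Lie groups of type $A_n$ as Galois groups over $\mathbb Q$*, arXiv:2604.27402.

[R] S. Reiter, *Galoisrealisierungen klassischer Gruppen*, J. reine angew. Math. 511 (1999).

[TV] J. G. Thompson, H. Völklein, *Symplectic groups as Galois groups*, J. Group Theory 1 (1998).

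[ZS] A. E. Zalesskii, V. N. Serezhkin, *Linear groups generated by transvections*, Math. USSR Izv. 10 (1976).

[Z1] D. Zywina, *The inverse Galois problem for $\mathrm{PSL}_2(\mathbb F_p)$*, Duke Math. J. 164 (2015).

[Z2] D. Zywina, *The inverse Galois problem for orthogonal groups*, arXiv:1409.1151.
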